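\documentclass[11pt,fleqn]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\sd}{\operatorname{side}}
\newcommand{\vc}{\operatorname{vec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{A stacker crane approximation scheme in every fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stacker crane problem asks for the shortest tour of a vehicle that must carry $n$ items, one at a time, from their sources to their destinations. Frederickson, Hecht and Kim \cite{FHK78} gave a $\frac95$-approximation in the seventies. The problem generalizes the traveling salesman problem, but the geometric approximation schemes for the latter do not apply to it. We show that the stacker crane problem has a polynomial-time approximation scheme in Euclidean space of every fixed dimension. The scheme is randomized, and the exponent of $n$ in its runtime is an absolute constant.

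The main ingredient is a structural theorem: the cost of serving a set of requests is an approximately convex function of the flow that enters and leaves it. Our result also yields an approximation scheme for the $m$-paths problem of Sitters \cite{Sit25} in every fixed dimension.
\end{abstract}

\section{Introduction}
Let $R$ be a multiset of $n$ {\em requests}, each an ordered pair $(u,v)$ of points of $\RR^d$. A {\em tour} of $R$ is a closed route that includes a separate direct trip from $u$ to $v$ for every request. The {\em stacker crane problem} is to find a tour of minimum length $\OPT(R)$. It is also known as the non-preemptive dial-a-ride problem with unit capacity. When $u=v$ in every request, it is the traveling salesman problem (TSP).

The problem was introduced by Frederickson, Hecht and Kim \cite{FHK78}, who gave a $\frac95$-approximation for general metrics. To our knowledge, no better polynomial-time guarantee has been published for worst-case Euclidean inputs. This is in contrast to Euclidean TSP, which has had a polynomial-time approximation scheme (PTAS) since the work of Arora \cite{Aro98} and Mitchell \cite{Mit99}.

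Those schemes modify a tour so that it crosses the boundary of each cell of a dissection only a few times, and to do so they reverse parts of the tour. Requests cannot be reversed. They can force the empty vehicle to cross a boundary many times in the same direction and at many different places, and each of these trips may serve short requests on its way. A dynamic program cannot afford to record such a crossing pattern. We prove that it does not need to:

\begin{theorem}\label{thm:main}
For every fixed $d \ge 2$ there is a randomized algorithm which, given $n$ requests $R$ in $\RR^d$ and $0<\eps<\frac12$, returns a tour of expected length at most $(1+\eps)\OPT(R)$. Its runtime is $2^{(c/\eps)^{O(d)}} n^{O(1)}$, where $c$ depends only on $d$ and the exponent of $n$ is an absolute constant.
\end{theorem}

We begin with instances that are sparse at every scale, for which dynamic programming does succeed (Theorem \ref{thm:sparse} in Section \ref{sec:sparse}). Next we show that two partial solutions for the same requests can be mixed into one that has nearly their average cost and nearly their average boundary flow (Theorem \ref{thm:convex} in Section \ref{sec:convex}). Finally, we break a general instance into sparse pieces (Section \ref{sec:general}). The flow between the pieces is chosen by a linear program, and convexity shows that little is lost in this relaxation.

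\paragraph{Related work.}
The stacker crane problem is polynomial on paths and cycles \cite{AK88} and on networks of fixed topology \cite{CSX24}, and is NP-hard on trees \cite{FG93}. An asymptotically optimal algorithm is known for random Euclidean requests \cite{TPF13}.

We use several known techniques. Random dissections and portals are due to Arora \cite{Aro98}; see \cite{RS98,KNW21} for portals that adapt to the input or to the tour. Removing dense areas in order to leave sparse instances goes back to Bartal, Gottlieb and Krauthgamer \cite{BGK12}, and was used for spanners by Gottlieb \cite{Got15}. Our decomposition combines exponential ball carving \cite{LS93,Bar96} with the ball growth construction of Jerrard and Sandier \cite{Jer99,San98}. Mixing two flows in layers parallel to their difference is a discrete form of lamination in the calculus of variations, and the passage from midpoints to general averages is in the spirit of Hyers and Ulam \cite{HU52}.

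\paragraph{Application to the $m$-paths problem.}
Given points $a,b$ and a finite set $X$, the {\em $m$-paths problem} asks for $m$ paths from $a$ to $b$ that together visit $X$ and have minimum total length. Sitters \cite{Sit25} isolated this problem as the core of Euclidean capacitated vehicle routing, and gave an approximation scheme with runtime $n^{O(\log\log n)}$ in the plane. Theorem \ref{thm:main} gives a PTAS in every fixed dimension. We may assume $m\le|X|$, since any further paths are straight. Take $m$ requests $(b,a)$, and a request $(x,x)$ for each $x\in X$. Tours correspond to $m$-paths solutions with an added length of $m|a-b|$, which is at most the $m$-paths optimum.

Sitters' reduction from vehicle routing needs a version of the problem with several kinds of paths, so we do not obtain a scheme for vehicle routing itself. A PTAS for Euclidean capacitated vehicle routing was recently announced by Friggstad et al.\ \cite{FGMRS26}. We have not seen its full text, and claim no priority for this application where the two overlap.

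\subsection{Preliminaries and notation}

\noindent{\bf Conventions.}
Constants in $O(\cdot)$ may depend on $d$, except in exponents. Cubes are closed and axis-parallel, and $3Q$ is the cube concentric with $Q$ of three times its side. Logarithms are to base 2. Operations on real numbers have unit cost.

The endpoints of requests are called {\em terminals}. Their diameter $\Delta$ is at most $\OPT(R)$, so moving them to a grid of spacing $\eps\Delta/n$ changes the cost of any order of service by $O(\eps)\OPT(R)$. We therefore assume that all terminals lie in $\{0,\ldots,2^L-1\}^d$, where $n\le 2^L$ and $L=O(\log(n/\eps))$. We fix an integer $\kappa=O(1/\eps+\log L)$ that exceeds a sufficiently large constant (depending on $d$) and satisfies
\[ \kappa\ge 1/\eps, \qquad L\le 2^{\kappa/2}. \]
It suffices to achieve ratio $1+O(1/\kappa)$ in time $2^{\kappa^{O(d)}}n^{O(1)}$, because $2^{(\log\log n)^{O(d)}}=n^{o(1)}$.

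\smallskip\noindent{\bf Flows.}
A {\em flow} $F$ is a finite multiset of arcs, that is, directed segments in $\RR^d$. Its total length is $w(F)$. Its {\em boundary} $\partial F$ assigns to each point its in-degree minus its out-degree. The vector $\vc(F)=\sum_{(u,v)\in F}(v-u)$ depends only on $\partial F$. Connectivity always ignores directions.

\smallskip\noindent{\bf Transport.}
A {\em demand} is a finitely supported function $b:\RR^d\to\RR$ with sum zero. We write $|b|_1=\sum_x|b(x)|$, and $\|b\|$ for the minimum cost of transporting the negative part of $b$ to its positive part. This is a norm, and by linear programming duality $\|b\|=\sup_\phi\sum_x\phi(x)b(x)$, over all 1-Lipschitz functions $\phi$. We have $\|\partial F\|\le w(F)$. If $b$ is integral, then some flow of $|b|_1/2$ arcs on the support of $b$ has boundary $b$ and length $\|b\|$. We call it an {\em optimal transport} for $b$. Every demand has an integral {\em rounding}, a demand obtained by rounding each entry up or down.

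\section{Background: Covers and dissections}\label{sec:background}
This section collects some elementary facts. A {\em cover} of $R$ is a connected flow that contains $R$ as a sub-multiset. Its remaining arcs are called {\em free}. By Euler's theorem, tours are the same as covers with boundary zero. For a demand $b$, define
\[ g_R(b)=\inf\{\,w(F)+\|\partial F-b\| \;:\; F \text{ is a cover of } R\,\}. \]
Let $\mu$ be the length measure, with multiplicity, on the requests together with a minimum spanning tree of the terminals. Its total mass is the {\em weight} $\omega(R)$. Clearly $\omega(R)\le2\OPT(R)$.

\begin{lemma}\label{lem:basic}
For all demands $b,b'$ and every cube $Q$:
\begin{enumerate}
\item Continuity: $|g_R(b)-g_R(b')|\le\|b-b'\|$.
\item Size: $\max\{\|b\|,\omega(R)/3\}\le g_R(b)\le\|b\|+2\omega(R)$.
\item Integrality: If $b$ is integral and supported on terminals, then $g_R(b)$ is the infimum length of a cover with boundary exactly $b$.
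\item Local weight: Any set of terminals in $Q$ has a spanning tree of length $O(\mu(3Q)+\sd(Q))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) and the bound $g_R(b)\ge\|b\|$ follow from the triangle inequality. Recall that a minimum spanning tree is at most twice as long as any connected network containing its points. Hence every cover has length at least $\omega(R)/3$. Traversing the tree and the requests in both directions gives a tour of length $2\omega(R)$, which completes (ii). For (iii), add to $F$ an optimal transport for $b-\partial F$.

For (iv), intersect the spanning tree with $3Q$. Unless the whole tree lies in $3Q$, each component that meets $Q$ has length at least $\sd(Q)$. Join each such component to a corner of $Q$.
\end{proof}

A {\em dissection} splits a root cube into $2^d$ equal children, and continues recursively. The resulting cubes are its {\em cells}. Under a uniformly random shift, a flow $F$ crosses the boundaries of the cells of side $x$ an expected $O(w(F)/x)$ times. So for each level,
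\begin{equation}\label{eq:cross}
\EE\sum_{Q\text{ in the level}}\sd(Q)\cdot(\text{number of crossings of the boundary of }Q)=O(w(F)).
\end{equation}

\section{An approximation scheme for sparse instances}\label{sec:sparse}
Let $\omega(R,Q)$ be the length of a minimum spanning tree of the terminals in $Q$, plus the length of the requests with both ends in $Q$. We call $R$ {\em $s$-sparse} if $\omega(R,Q)\le s\cdot\sd(Q)$ for every cube $Q$. We will need to handle
\[ s=2^{\kappa^{29}}, \qquad\text{and we set } H=s^2. \]
The number of portals in a cell must therefore be polylogarithmic in $s$. We choose the portals in Section \ref{sec:portals}, and give the dynamic program in Section \ref{sec:dp}.

\subsection{Portals for cells with few crossings}\label{sec:portals}
Choose $a$ uniformly from $\{0,\ldots,2^L-1\}^d$. Take the root $[-\frac12,2^{L+1}-\frac12]^d-a$, and dissect it down to unit cells. Cells of {\em level} $j$ have side $2^j$. The {\em fine grid} of a cell is the grid of $(2^\kappa+1)^d$ equally spaced points that includes its corners.

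Fix a flow $T$ on the terminals. A {\em crossing} is an intersection of an arc of $T$ with a hyperplane $x_i\in\mathbb{Z}+\frac12$. There are $O(w(T))$ crossings. If an arc meets several hyperplanes at one point, we order these crossings arbitrarily. Then every arc passes through a sequence of unit cells, and each crossing belongs to the common facet of two of them.

\begin{lemma}\label{lem:portals}
Each crossing $c$ on the boundary of a level-$j$ cell can be given a portal $\pi_j(c)$, which lies on the fine grids of both adjacent level-$j$ cells, with the following properties:
\begin{enumerate}
\item Number: The crossings of one cell use $\kappa^{O(d)}$ distinct portals of its level.
\item Detour: Let $J$ be the largest level at which $c$ is on the boundary of a cell with at most $H$ crossings. The detour of $c$ is the length of the path $c,\pi_0(c),\ldots,\pi_J(c)$, or zero if there is no such level. The expected sum of all detours is $O(w(T)/\kappa)$.
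\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=\lceil30\log\kappa\rceil$, and fix a hyperplane. For each $i\ge-\beta$, the dissection (continued below the unit cells) divides the hyperplane into $(d-1)$-cubes of side $2^i$. Assign each crossing to a cube of side $2^{-\beta}$ that contains it and lies in its unit facet. An {\em $i$-group} is the set of crossings in one cube of side $2^i$.

The {\em leader} of a $(-\beta)$-group is any of its members. Every other group takes the leader of its largest subgroup one level down, with ties broken by a fixed rule. Let $\pi_j(c)$ be a nearest point of the fine grid to the leader of the $(j-\beta)$-group of $c$, chosen by a fixed rule.

\noindent{\bf (i)} A facet of a level-$j$ cell holds at most $2^{\beta(d-1)}$ groups of level $j-\beta$.

\noindent{\bf (ii)} Condition on all coordinates of $a$ except the one normal to the hyperplane. This fixes the groups and their leaders. The hyperplane still bounds cells of level $j\le L$ with probability $2^{-j}$.

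The first step of the detour has length $O(2^{-\beta})$. The step from $\pi_{j-1}(c)$ to $\pi_j(c)$ has length $O(2^{j-\kappa})$, plus $O(2^{j-\beta})$ if the leader changes. When the leader changes, the group of $c$ at least doubles in size. For $j\le J$ this group has at most $H$ members. So the second term can arise only in a fixed set of at most $\log H$ levels. The expected detour of $c$ is therefore $O(2^{-\beta}\log H+L2^{-\kappa})=O(1/\kappa)$.
\end{proof}

\subsection{The dynamic program}\label{sec:dp}

\begin{theorem}\label{thm:sparse}
Given an $s$-sparse instance $R$, a tour of expected length $(1+O(1/\kappa))\OPT(R)$ can be computed in time $2^{\kappa^{O(d)}}|R|^{O(1)}$.
\end{theorem}

\begin{proof}
For every request of length $\ell\ge\kappa$, round its coordinates down to multiples of the largest power of two not exceeding $\ell/\kappa$. This changes the cost of any order of service by $O(w(R)/\kappa)$. Now for any cube $Q$ and any $\rho\ge1$, the requests of length at least $\sd(Q)/\rho$ have only $O(\kappa\rho)^d$ distinct endpoints in $Q$.

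The new instance is $O(s)$-sparse. Indeed, requests of length at most $\sqrt d\,\sd(Q)$ with an endpoint in $Q$ come from a cube of side $O(\sd(Q))$, and each was moved by less than its own length. Longer requests contribute $O(\kappa)^d$ terminals. From here on, $R$ is the new instance and $T$ is an optimal tour for it, with all vertices at terminals. We regard $T$ as starting and ending at a fixed terminal $v_0$.

Take the random dissection, but do not split cells that have no terminals. A request of length $\ell$ is {\em bad} if $\ell=0$, or if some cell of side greater than $\kappa\ell$ contains exactly one of its ends. The latter has probability $O(1/\kappa)$. We keep the ends of bad requests as terminals, but regard their arcs in $T$ as free. At the end we add each bad request and its reverse to the solution, at expected cost $O(w(R)/\kappa)$. The other requests are {\em good}.

A terminal in a cell $Q$ is {\em exposed} if it is $v_0$, or if it is an end of a good request whose other end is outside $Q$. By the rounding, a cell has $\kappa^{O(d)}$ exposed terminals.

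\smallskip\noindent{\bf States.}
A state of $Q$ is a triple $(P,b,\Pi)$. The set $P$ consists of the exposed terminals and up to $\kappa^{O(d)}$ points of the fine grid, as in Lemma \ref{lem:portals}(i). Further, $b$ is an integral demand on $P$ with entries in $[-2H,2H]$, and $\Pi$ is a partition of $P$.

A flow {\em realizes} the state if it contains the good requests inside $Q$, has boundary $b$, connects each class of $\Pi$, and connects each of its own vertices and each terminal of $Q$ to $P$. For every state we keep the shortest realization given by the following two rules. In both, $E$ is a flow with at most $2H$ copies of each arc.

{\em Merging.} Choose a state $(P_i,b_i,\Pi_i)$ for each child, if $Q$ has children. Let $U=P\cup\bigcup_iP_i$, and if $Q$ is a unit cell add to $U$ its terminal, if any. Choose $E$ on $U$ so that it contains the good requests joining distinct children and $\partial E+\sum_ib_i=b$. We require that $E$ and the partitions $\Pi_i$ together connect each class of $\Pi$, and connect every point of $U$ to $P$. The realization is the union of $E$ and the flows of the children.

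{\em Doubling.} If $P\neq\emptyset$, choose $E$ on $P$ with $\partial E=b$. Add a closed walk of length $O((s+|P|)\sd(Q))$ that contains the requests inside $Q$, the terminals of $Q$, and $P$. This walk is obtained by doubling the requests and a spanning tree.

Both rules give valid realizations. A realization of the root state with $P=\{v_0\}$ becomes a tour when the bad requests and their reverses are added.

\smallskip\noindent{\bf Cost.}
Call a cell {\em busy} if it has children, and $T$ crosses their boundaries more than $H$ times in total. Consider the cells with no busy proper ancestor. Each has at most $H$ crossings on its own boundary. We apply doubling to the busy ones among them, and merging to the others.

A {\em visit} to a level-$j$ cell $Q$ is a maximal part of $T$ made up of portions of free arcs in $Q$ and of good requests inside $Q$. (It may be a single terminal.) Each end of a visit is either an exposed terminal or a crossing $c$ of a free arc, and in the second case we move it to $\pi_j(c)$. There are at most $H+1$ visits. Let $P$ be the set of their ends, let $b$ count final ends minus initial ends, and let $\Pi$ be generated by joining the two ends of each visit. This is a state of $Q$.

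If $Q$ is busy or has no terminals, let $E$ have one direct arc for each visit. For a unit cell with a terminal do the same, but pass through the terminal whenever the visit does. In any other cell, each visit is a concatenation of visits to children and of good requests joining distinct children. A free arc that passes between two children uses the same portal in both. So let $E$ consist of these requests, together with a suitably directed arc between $\pi_{j-1}(c)$ and $\pi_j(c)$ for each crossing $c$ of the boundary of $Q$ by a free arc. Every point of $U$ lies on a visit to $Q$, so the conditions of the merging rule hold.

By the triangle inequality, the flows $E$ have total length at most $w(T)$ plus twice the sum of the detours. By \eqref{eq:cross}, the expected sum of the sides of the busy cells is $O(Lw(T)/H)$. So the closed walks have expected total length $O(sLw(T)/H)=O(w(T)/\kappa)$. Lemma \ref{lem:portals}(ii) completes the bound.

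\smallskip\noindent{\bf Runtime.}
There are $O(|R|L)$ cells. Since $|U|$ and $\log H$ are $\kappa^{O(d)}$, each cell has $2^{\kappa^{O(d)}}$ choices of states and of $E$.
\end{proof}

\section{Approximate convexity of covers}\label{sec:convex}
In this section we show that $g_R$ is nearly convex. Only existence is claimed here, and the constructions are not part of the algorithm. Given two covers, we will divide space into cells and use one of the two covers in each cell. The choice is a sign for each cell, and we need the signed sum of the differences between the covers to have a boundary of small norm. Section \ref{sec:parallel} finds such signs when the difference consists of nearly parallel arcs. Section \ref{sec:mix} reduces the general case to this one. Throughout,
\[ \eta=\kappa^{-3},\qquad A=2^{4\kappa}. \]

\subsection{Signs for nearly parallel flows}\label{sec:parallel}
Write points as $(t,y)\in\RR\times\RR^{d-1}$. A {\em strand} is the graph of a continuous piecewise linear function $\gamma:[0,\ell]\to\RR^{d-1}$, directed by increasing $t$. Its {\em variation} is $\int|\gamma'|\,dt$.

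Strands $\gamma_1,\ldots,\gamma_K$ are {\em generic} if, for almost every unit vector $\xi\in\RR^{d-1}$, ties among the numbers $\langle\xi,\gamma_i(t)\rangle$ occur at only finitely many $t$, and for one pair at a time. Arbitrarily small independent random translations make any family generic almost surely. We first show that the strands below a random level of a random projection carry close to half of the flow.

\begin{lemma}\label{lem:level}
Let $\gamma_1,\ldots,\gamma_K$, $K\ge1/\eta$, be generic strands of total variation $V$, with values in a set of diameter $O(\eta\ell)$. Choose uniformly a unit vector $\xi$ and an integer $k$ with $|k-K/2|\le\eta K$. Let $\tau_i(t)=1$ if fewer than $k$ indices $j$ satisfy $\langle\xi,\gamma_j(t)\rangle<\langle\xi,\gamma_i(t)\rangle$, and let $\tau_i(t)=-1$ otherwise. Let $S$ be the flow obtained from the strands by reversing the parts with sign $-1$. Then
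\[ \EE\|\partial S\|=O(\eta K\ell+V/\eta). \]
\end{lemma}

\begin{proof}
At each end of $[0,\ell]$ the signs sum to $2k-K$. So the part of $\partial S$ at the two ends has norm at most $|2k-K|\ell+O(\eta K\ell)=O(\eta K\ell)$. The rest of $\partial S$ arises when two strands $i,j$ tie and exchange signs, which contributes at most $2|\gamma_i(t)-\gamma_j(t)|$ to the norm. A given tie causes an exchange for at most one value of $k$, and so with probability at most $1/(\eta K)$.

Let $u=\gamma_i-\gamma_j$. If $u$ is linear on an interval and turns there through an angle $\alpha$ about the origin, then $\langle\xi,u\rangle$ vanishes in this interval with probability $\alpha/\pi$. Since $|u|\,d\alpha\le|du|$, the expected sum of $|u(t)|$ over all ties of the pair is at most $\int|u'|\,dt$. (Ties with $u(t)=0$ contribute nothing.) Summed over all pairs, this is at most $KV$.
\end{proof}

Next we transfer the signs from strands to cells.

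\begin{lemma}\label{lem:signs}
Let a cube $B$ be partitioned into cubes $z$ of $O(2^\kappa)$ distinct sides, all at most $\sd(B)/A$. Let $G_z$ be a flow in $z$, let $G$ be the union of these flows, and put $X=w(G)-|\vc(G)|$. For $\theta\ge1$, let $X_\theta$ be the total length of those $G_z$ with $w(G_z)>\theta\sd(z)$. Then there are signs $\sigma_z=\pm1$ with
\[
\Big\|\sum_z\sigma_z\partial G_z\Big\|
=O\Big(\eta w(G)+\frac{X}{\eta^3}+\frac{\sd(B)|\partial G|_1}{\sqrt A}+\theta A^{2d+2}\sd(B)+X_\theta\Big).
\]
\end{lemma}

\begin{proof}
Choose orthonormal coordinates $(t,y)$ with the $t$-axis along $\vc(G)$ (arbitrarily, if this vector is zero). The {\em excess} of a part of $G$ is its length minus its net progress in $t$. Excess is nonnegative and additive, and its total is $X$. Below we discard some parts of $G$ and add some chords. Whatever signs these receive, they affect the norm by at most their length.

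\smallskip\noindent{\bf Strands.}
Decompose $G$ into $|\partial G|_1/2$ open walks and some closed walks. The closed walks have total length at most $X$, and we discard them. Call a position on an open walk {\em regular} if every subwalk that starts or ends there has excess at most half of its length. The other positions are covered by subwalks that violate this bound. Passing to a subcover of overlap two, we see that they have total length $O(X)$.

The regular positions form a closed semialgebraic set, and so a finite union of intervals. Replace each gap between these intervals by its chord, and discard the irregular ends of the walk. What remains of each walk is the graph of a 2-Lipschitz piecewise linear function of $t$. An arc at angle $\psi$ to the axis satisfies $\sin\psi\le\eta^2+(1-\cos\psi)/\eta^2$, and chords do not increase variation. So the total variation of the graphs is
\[ V\le\eta^2w(G)+X/\eta^2. \]

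Let $\ell=\sd(B)/\sqrt A$. Cut space into slabs of length $\ell$ in $t$. Cut the slabs into {\em boxes} by a randomly shifted grid of side $\eta\ell$ in $y$. The part of a graph that spans a whole slab is a strand, and there are at most $w(G)/\ell$ strands. Discard the remaining parts, which have length $O(\ell|\partial G|_1)$.

Every cube $z$ has diameter at most $\zeta=\sqrt d\,\ell/\sqrt A$. Discard each strand that comes within $\zeta$ of a side wall of a box. For a strand of variation $v$ this has probability $O((v+\zeta)/(\eta\ell))$. So we can fix the shift such that the length lost is $O(V/\eta+\eta w(G))$.

Finally, let $K_0=\theta A^{d+2}$, and discard the strands of every box left with fewer than $K_0$ of them. As $O(A^d)$ boxes meet $B$, this loses length $O(\theta A^{2d+2}\sd(B))$. We make the surviving strands generic by arbitrarily small translations. Since they consist of finitely many chords and parts of the flows $G_z$, this has an arbitrarily small effect on the norm, for every choice of $\sigma$.

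\smallskip\noindent{\bf Signs.}
Apply Lemma \ref{lem:level} in each surviving box. The resulting flows have boundaries of expected total norm $O(\eta w(G)+V/\eta)$. If the center $(t_z,y_z)$ of $z$ lies in such a box, let $\sigma_z=1$ exactly when fewer than $k$ of its $K$ strands satisfy $\langle\xi,\gamma_j(t_z)\rangle<\langle\xi,y_z\rangle$. The other signs are arbitrary. It remains to bound the length on which $\sigma$ and $\tau$ disagree.

Call a strand $j$ of this box {\em near} $z$ if $|\gamma_j(t_z)-y_z|\le A\sd(z)$. Call $z$ {\em crowded} if at least $K_0/A$ strands are near it. Each near strand has length at least $\sd(z)$ within distance $O(A\sd(z))$ of $z$. For the cubes of one size, these neighborhoods have overlap $O(A^d)$. So the sides of all crowded cubes sum to $O(2^\kappa A^{d+1}w(G)/K_0)$, and their flows have total length at most
\[ X_\theta+O(\theta2^\kappa A^{d+1}w(G)/K_0)=X_\theta+O(\eta w(G)). \]
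The points within $\zeta$ of the two ends of their slab account for a further length of $O(\eta w(G))$.

Take any other point $(t,\gamma_i(t))$ of a surviving strand that comes from some $G_z$. The center of $z$ lies in the same box. For each $j$, the vectors $\gamma_j(t_z)-y_z$ and $\gamma_j(t)-\gamma_i(t)$ differ by $O(\sd(z))$, since strands are 2-Lipschitz. If $j$ is not near $z$, the angle between them is $O(1/A)$. In that case their inner products with $\xi$ differ in sign with probability $O(1/A)$.

As $z$ is not crowded, the two counts that define $\sigma_z$ and $\tau_i(t)$ differ by $O(K/A)$ in expectation. The random threshold $k$ separates them with probability $O(1/(\eta A))=O(\eta)$. Hence the expected length of the remaining disagreement is $O(\eta w(G))$. Summing all terms and using the bound on $V$ proves the lemma.
\end{proof}

\subsection{Extension to arbitrary covers}\label{sec:mix}
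The difference of two covers need not be nearly parallel anywhere. We will find two nested partitions such that it becomes nearly parallel in the cells of the coarser one, once it is straightened in the cells of the finer one.

\begin{lemma}\label{lem:mix}
Let the terminals of $R$ have diameter $\Delta>0$. Let $F_1,F_2$ be covers with all vertices at terminals, having $m\le2^{2^\kappa}$ arcs in all and total length $W$. Suppose that $\Delta(|\partial F_1|_1+|\partial F_2|_1)=O(\kappa^3W)$. Then
\[ g_R\Big(\frac{\partial F_1+\partial F_2}{2}\Big)\le\frac W2+O(\eta W)+2^{O(\kappa^{26})}\Delta. \]
\end{lemma}

\begin{proof}
We first spread out the free arcs. Replace each free arc $(u,v)$ by the path $u,u+h,v+h,v$, with an independent uniform $h\in[0,\Delta/m]^d$. The short arcs of these paths have total length $O(\Delta)$. This is absorbed by the last term of the claim, so we let $W$ denote the new total length.

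Let $x_0=\Delta/m^3$. Since $d\ge2$, a given point of a translated arc is within $\sqrt d\,x_0$ of some other translated arc with probability $O(1/m)$. The arcs have total length $O(m\Delta)$, so we can fix the translations such that these points have total length $O(\Delta)$. Now consider a cube of side $x_0$ that contains free length more than $2\sqrt d\,x_0$. Either it meets two translated arcs, or half of its free length is on short arcs. So in any grid of side $x_0$, these {\em overfull} cubes contain free length $O(\Delta)$ in total.

\smallskip\noindent{\bf Partitions.}
Let $I=2\eta^{-4}$, and let $\theta_i=A^{\kappa I(I+1-i)}$ for $0\le i\le I$. Note that $\theta_0=2^{O(\kappa^{26})}$. Take a randomly shifted dissection, whose root has side $O(\Delta)$ and contains both covers, and whose smallest cells have side $x_0/A^I$. It has $O(2^\kappa)$ levels. By \eqref{eq:cross}, we can fix the shift so that no vertex lies on a cell boundary and
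\begin{equation}\label{eq:all}
\sum_{\text{all cells }z}\sd(z)\cdot(\text{number of crossings of the boundary of $z$ by }F_1,F_2)=O(2^\kappa W).
\end{equation}

Define a partition $\mathcal P_i$ as follows. Starting from the root, split every cell whose side exceeds $x_0$ and whose free length exceeds $\theta_i$ times its side. Then divide each resulting cell into cells whose side is smaller by a factor $A^i$. These partitions have three properties.
\begin{enumerate}
\item Each cell of $\mathcal P_{i+1}$ lies in a cell of $\mathcal P_i$ of at least $A$ times its side.
\item The sides of the cells of $\mathcal P_i$ and their ancestors sum to $S_i=O(A^{di}(2^\kappa W/\theta_i+\Delta))$. This is because the cells split at one level of the first stage have sides summing to at most $W/\theta_i$.
\item Each $z\in\mathcal P_i$ has free length at most $\theta_iA^i\sd(z)$, unless it lies in an overfull cube.
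\end{enumerate}

Let $D$ consist of the free arcs of $F_1$ and the reversed free arcs of $F_2$, and let $D_z$ be its part in a cell $z$. Then $\partial D=\partial F_1-\partial F_2$. By \eqref{eq:all} and the assumption of the lemma, for every $i$,
\begin{equation}\label{eq:ends}
\sum_{z\in\mathcal P_i}\sd(z)|\partial D_z|_1=O(2^\kappa W).
\end{equation}
The numbers $\Lambda_i=\sum_{z\in\mathcal P_i}|\vc(D_z)|$ are nondecreasing and at most $W$. So we can fix $i\le I-2$ with $\Lambda_{i+2}-\Lambda_i\le\eta^4W$.

\smallskip\noindent{\bf Straightening.}
For $z\in\mathcal P_{i+1}$, let $G_z$ be an optimal transport for $\partial D_z$. It lies in $z$, and $w(G_z)\le w(D_z)$. For a better bound, take a 1-Lipschitz function $\phi$ and convolve it with a smooth bump of radius $\rho=\sd(z)/\sqrt A$. The result $\tilde\phi$ is within $\rho$ of $\phi$. Its gradient has norm at most 1 and is $O(1/\rho)$-Lipschitz, and so varies by $O(1/\sqrt A)$ on each cell $z'\subset z$ of $\mathcal P_{i+2}$. Integrating $\nabla\tilde\phi$ along $D_z$ and taking the supremum over $\phi$ gives
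\[ w(G_z)=\|\partial D_z\|\le\rho|\partial D_z|_1+\sum_{z'\subset z}|\vc(D_{z'})|+O(w(D_z)/\sqrt A). \]
By \eqref{eq:ends}, it follows that $\sum_zw(G_z)\le\Lambda_{i+2}+O(2^{-\kappa}W)\le\Lambda_i+O(\eta^4W)$.

Now apply Lemma \ref{lem:signs} in each $B\in\mathcal P_i$, with $\theta=\theta_{i+1}A^{i+1}$. The flow $G$ in $B$ has the same boundary as $D_B$, and hence the same vector. So the values of $X$ sum to $O(\eta^4W)$. The third terms of the lemma sum to $O(2^{-\kappa}W)$, by \eqref{eq:ends}. The fourth terms sum to $O(\theta A^{2d+2}S_i)$, which is $O(\eta W+\theta_0\Delta)$ because $\theta_i/\theta_{i+1}=A^{\kappa I}$. The values of $X_\theta$ sum to $O(\Delta)$, by (iii). We obtain signs on $\mathcal P_{i+1}$ with
\begin{equation}\label{eq:disc}
\Big\|\sum_z\sigma_z\partial D_z\Big\|=O(\eta W+\theta_0\Delta).
\end{equation}

\smallskip\noindent{\bf The mixed cover.}
Let $F$ consist of $R$, the free part of $F_1$ in the cells of sign $1$, and the free part of $F_2$ in the cells of sign $-1$. Negating all signs if necessary, we have $w(F)\le W/2$. Also,
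\[ \partial F=\tfrac12(\partial F_1+\partial F_2)+\tfrac12\sum_z\sigma_z\partial D_z. \]
By \eqref{eq:disc}, it remains only to connect $F$. We do this with pairs of opposite arcs, which do not change the boundary.

In each cell $z\in\mathcal P_{i+1}$ and in each of its ancestors, add a grid graph whose spacing is a $1/A$ fraction of the side. Every cell shares a corner with its parent, so the union of the grids is connected. Its length is $O(A^dS_{i+1})=O(\eta W+\theta_0\Delta)$. Then attach to the grid of $z$ every crossing of its boundary by a free arc, and every terminal in $z$ that is an end of a request whose other end is outside $z$. By \eqref{eq:all}, this costs $O(2^\kappa W/A)$.

Inside $z$, the flow $F$ agrees with one of the two covers. That cover is connected and is not contained in $z$. So every vertex of $F$ in $z$ is connected to an attached point, and the result is a cover.
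\end{proof}

\begin{theorem}\label{thm:convex}
Let $R$ have $O(2^L)$ requests, with terminals of diameter $\Delta>0$. Let $N$ be a set of terminals at mutual distance at least $\Delta/\kappa^3$, and let $\mathcal B$ be the set of demands $b$ on $N$ with $\|b\|\le\kappa\,\omega(R)$. Then every random demand $b$ with finitely many values, all in $\mathcal B$, satisfies
\[ g_R(\EE b)\le(1+O(1/\kappa))\,\EE g_R(b)+2^{\kappa^{27}}\Delta. \]
\end{theorem}

\begin{proof}
Write $g=g_R$ and $\omega=\omega(R)$. We have $|N|=\kappa^{O(d)}$ and $\omega=O(2^L\Delta)$. Every demand on $N$ satisfies $\Delta|b|_1\le2\kappa^3\|b\|$. The set $\mathcal B$ is convex, and $g=O(\kappa\omega)$ on it by Lemma \ref{lem:basic}(ii).

Take $b\in\mathcal B$, a rounding $\hat b$ of it, and a cover with boundary $\hat b$ and length at most $g(\hat b)+\Delta$. Being connected, this cover decomposes into $|\hat b|_1/2$ walks between points of $N$, or is one closed walk if $\hat b=0$. Shortcut each maximal run of free arcs, and add a closed walk through $N$. This gives a cover on the terminals with boundary $\hat b$, with $\kappa^{O(d)}2^L$ arcs, and of length at most $g(b)+O(|N|\Delta)$. Applying Lemma \ref{lem:mix} to two such covers, and then Lemma \ref{lem:basic}(i), we get for all $b_1,b_2\in\mathcal B$
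\[ g\Big(\frac{b_1+b_2}2\Big)\le\frac{g(b_1)+g(b_2)}2+\delta,\qquad\delta=O(\omega/\kappa^2)+2^{O(\kappa^{26})}\Delta. \]

By Carath\'eodory's theorem for the points $(b,g(b))$, we may assume that $b$ takes at most $|N|+2$ values. Round their probabilities to multiples of $2^{-k}$, where $k=\lceil\log(\kappa^2|N|)\rceil=O(\log\kappa)$. This changes $g(\EE b)$ and $\EE g(b)$ by $O(\omega/\kappa)$. Now $b$ is uniform on a list of $2^k$ demands, and $k$ rounds of the midpoint inequality give $g(\EE b)\le\EE g(b)+k\delta$. The theorem follows, since $\omega\le3\EE g(b)$.
\end{proof}

\section{An approximation scheme for general instances}\label{sec:general}
We now describe a recursive algorithm. A call receives a sub-multiset $R$ of the input requests, with terminals of diameter $\Delta$ and with its own measure $\mu$. The case $\Delta=0$ is trivial. Otherwise we partition the terminals into {\em pieces}, and each piece into small {\em clusters}. The requests inside a cluster are solved recursively, and contracting the clusters makes each piece sparse. The recursion may have depth $\Theta(L)$, so nearly all of the error of a call must be charged to length that is not passed on to the clusters. Let
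\[ q=2^{\kappa^{28}},\qquad q'=qe^{2\kappa^2}. \]

\noindent{\bf Sites.}
The {\em scales} are the powers of two from 1 up to the first that exceeds $\Delta$. For each scale $r$, take a maximal set of terminals at mutual distance at least $r$. Each of its points $y$ gives a {\em site} $(y,r)$. There is a single site of the top scale. Let $B_{y,r}$ be the cube of side $\kappa^2r$ centered at $y$. The site is {\em light} if $\mu(B_{y,r})\le qr$, and {\em heavy} otherwise.

\smallskip\noindent{\bf Growing cubes.}
Fix a light site. A cube $Q\subset B_{y,r}$ is {\em dense} if it is centered at a terminal, its side is a power of two and at least 1, and $\mu(Q)>q'\sd(Q)$. Choose disjoint dense cubes greedily in order of decreasing side, and triple them. Every dense cube lies in one of the tripled cubes, and the sides of the latter sum to at most $3qr/q'$.

Now let time $t$ run from $0$ to $\kappa^2$. Each cube expands about its center, with its side growing at a rate equal to its current value. Whenever two cubes meet, including at time 0, replace them by a cube that contains both and whose side is the sum of theirs. The sum of the sides grows by the factor $e^t$. So the diameters of the {\em final} cubes, those at time $\kappa^2$, sum to at most $r/\kappa$.

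For a point $x$, let $r\cdot h(x)$ be the measure of the set of radii $\rho\in[r,|x-y|]$ for which the sphere of radius $\rho$ about $y$ misses all final cubes. Then $h$ is $\frac1r$-Lipschitz, is constant on each final cube, vanishes within distance $r$ of $y$, and satisfies $h(x)\ge|x-y|/r-2$.

\smallskip\noindent{\bf Pieces and clusters.}
Process the light sites in order of decreasing scale. For each one, draw independently $Z\in[0,\kappa]$ with density proportional to $e^{-Z}$, and $t\in[0,\kappa^2]$ with density proportional to $e^{t/\kappa}$. The unassigned terminals $x$ with $h(x)\le Z$, if there are any, form a piece $P$ of scale $r_P=r$. They lie within $(\kappa+2)r$ of $y$. Terminals of $P$ that share a cube at time $t$ form a cluster, and the others are singleton clusters. Each terminal left at the end is a piece and a cluster by itself, of scale 0.

For a terminal $u$, let $r_u$ be the scale of its piece. Let $\delta_u\le r_u/\kappa$ be the diameter of the cube that defines its cluster, or 0 if there is none. Each pair $u,v$ of terminals has a type and a {\em charge} $Y_{uv}$:
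\begin{itemize}
\item It is {\em inner} if $u,v$ share a cluster. Then $Y_{uv}=0$.
\item It is {\em middle} if they share a piece but not a cluster. Then $Y_{uv}=\delta_u+\delta_v$.
\item It is {\em outer} otherwise. Then $Y_{uv}=(r_u+r_v)/\kappa$.
\end{itemize}

In each cluster choose a terminal as its {\em hub}, taking an end of an inner request if there is one. Write $\bar u$ for the hub of the cluster of $u$. The {\em contracted instance} $R_P$ has a zero-length request at each hub of $P$. It also has a request $(\bar u,\bar v)$ for each middle request $(u,v)$ of $P$ with $|\bar u-\bar v|>2(\delta_u+\delta_v)$. The other middle requests are {\em dropped}.

The {\em ports} $N_P$ are a maximal set of hubs of $P$ at mutual distance at least $r_P/\kappa$, so $|N_P|=\kappa^{O(d)}$. The port of $u$ is the one in its piece nearest to $\bar u$. It is within $2r_u/\kappa$ of $u$.

\begin{lemma}\label{lem:decomp}
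For some $\lambda=\kappa^{O(d)}Le^{-\kappa}$, the decomposition has the following properties:
\begin{enumerate}
\item Sparsity: Each $R_P$ is $O(q')$-sparse, and $\omega(R_P)=O(qr_P)$.
\item Scales: If the top site is heavy, then $\sum_Pr_P\le\kappa^{O(d)}L\,\omega(R)/q$. The same bound holds for the length of a closed walk, the {\em backbone}, that visits a port of every piece.
\item Charges: For all terminals $u,v$,
$\EE Y_{uv}\le|u-v|\,\big(O(1/\kappa)\Pr[u,v\text{ is not inner}]+\lambda\big)$.
\item Progress: Every cluster has diameter at most $\Delta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf (i)} Let $P$ come from the site $(y,r)$. It lies in a cube of side $3\kappa r$. A request $(\bar u,\bar v)$ of $R_P$ is at most twice as long as its original $(u,v)$, whose ends are within $|\bar u-\bar v|/2$ of its own. Lemma \ref{lem:basic}(iv) now gives $\omega(R_P)=O(\mu(B_{y,r})+\kappa r)=O(qr)$. This also proves sparsity for cubes of side at least $r$.

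Let $Q$ be a smaller cube. We may assume that it contains two hubs. Take a cube $Q^+$ centered at one of them, whose side is a power of two and is $O(\sd(Q))$, which contains $3Q$ and the originals of all nonzero requests of $R_P$ inside $Q$. Then $Q^+\subset B_{y,r}$. It is not dense, since otherwise the two hubs would share a cluster. So $\omega(R_P,Q)=O(\mu(Q^+)+\sd(Q))=O(q'\sd(Q))$.

\noindent{\bf (ii)} The cubes $B_{y,r}$ of one scale have overlap $\kappa^{O(d)}$. So the scales of all heavy sites sum to at most $\kappa^{O(d)}L\,\omega(R)/q$. Let $x$ be a terminal of a piece $P$. At every scale above $r_P$, the site nearest to $x$ is heavy, since otherwise $x$ would have been assigned earlier. If $r_P>0$, charge $P$ to this site at scale $2r_P$. Each site is charged $\kappa^{O(d)}$ times, which bounds $\sum_Pr_P$.

Now join each heavy site $(y,r)$ to the $O(1)$ heavy sites of scale $2r$ within distance $3r$. The sites nearest to $x$ then form a path to the top site. Join a port of $P$ to the start of this path, at cost $O(\kappa r_P)$. (If $r_P=0$, the path starts at $x$ itself.) Doubling and shortcutting this network gives the backbone.

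\noindent{\bf (iii)} Let $\ell=|u-v|$, and consider first the charge of an outer pair. Condition on the history before a light site $(y,r)$, with $u,v$ both unassigned. If they share a final cube of this site, then it cannot take just one of them. Otherwise, let $p$ be the probability that it takes at least one. In that event the pair is not inner.

At all values from $\min\{h(u),h(v)\}$ upward, the density of $Z$ is at most $p+2e^{-\kappa}$. So the site takes exactly one of the two with probability at most $\frac\ell r(p+2e^{-\kappa})$, and the charge is then at most $2r/\kappa$. Only one site can be the first to take $u$ or $v$, and only $\kappa^{O(d)}L$ sites can reach them. Summing over the sites gives the claimed bound for outer charges.

For the charge of a middle pair, condition on a site taking both $u$ and $v$. This does not affect the distribution of its time $t$. Let $t_1$ be the first time at which $u,v$ share a cube, or $\kappa^2$ if they never do. The pair is not inner with probability $p=(e^{t_1/\kappa}-1)/(e^\kappa-1)$. On $[0,t_1]$, the density of $t$ is at most $p/\kappa+e^{-\kappa}$.

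Before time $t_1$, the part of the segment $uv$ inside the cube containing $u$ grows at a rate of at least half the side of this cube, and merges only enlarge it. Hence $\int_0^{t_1}\delta_u\,dt=O(\ell)$, and likewise for $v$. The conditional expected charge is therefore $O(\ell)(p/\kappa+e^{-\kappa})$.

\noindent{\bf (iv)} We have $\delta_u\le r_u/\kappa\le2\Delta/\kappa$.
\end{proof}

We can now prove Theorem \ref{thm:main}.

\begin{proof}
Compute the decomposition, and solve the inner requests of each cluster recursively. If the top site is light, then there is a single piece $P$, and we compute a tour of $R_P$ by Theorem \ref{thm:sparse}. If it is heavy, we join the pieces as follows.

\smallskip\noindent{\bf Covers with a given boundary.}
Write $g_P=g_{R_P}$, and let $\mathcal B_P$ be the set of demands on $N_P$ of norm at most $\kappa\,\omega(R_P)$. Let $b$ be a rounding of a member of $\mathcal B_P$. By Lemma \ref{lem:decomp}(i) and the separation of the ports, $|b|_1=O(\kappa^2q)$.

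Add to $R_P$, as extra requests, the arcs of an optimal transport for $-b$. The new instance has sparsity $O(q'+\kappa^2q)\le s$, and its optimum is at most $g_P(b)+\|b\|$ by Lemma \ref{lem:basic}(iii). Apply Theorem \ref{thm:sparse}, delete the extra requests from the tour, and add a closed walk through the ports. This gives a cover of $R_P$ with boundary $b$. Since $\|b\|\le g_P(b)$, its length $c_P(b)$ satisfies
\begin{equation}\label{eq:menu}
g_P(b)\le c_P(b),\qquad\EE c_P(b)\le(1+O(1/\kappa))g_P(b)+\kappa^{O(d)}r_P.
\end{equation}

\noindent{\bf The linear program.}
Compute $c_P(b)$ for every piece and every integral $b\in\mathcal B_P$. Let $R_0$ be the flow obtained by moving the ends of all outer requests to their ports. Find probability distributions $x_P$ on the integral members of $\mathcal B_P$ that minimize
\[ \sum_{P,b}x_P(b)c_P(b)+\Big\|\partial R_0+\sum_{P,b}x_P(b)\,b\Big\|. \]
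With variables for the transport between ports, this is a linear program. Let $\mathrm{LP}$ be its value.

For each piece, let $\hat b_P$ be a rounding of $\sum_bx_P(b)b$, and compute a cover of $R_P$ with boundary $\hat b_P$, using fresh randomness. Take the union of these covers, the flow $R_0$, the backbone, and an optimal transport for $-\partial R_0-\sum_P\hat b_P$. This flow is connected and has boundary zero.

The terminals of $R_P$ have diameter at most $3\kappa r_P$, so Theorem \ref{thm:convex} applies to $R_P$ and $N_P$. (A piece with one hub has only the demand 0, and needs no rounding.) By that theorem, \eqref{eq:menu} and Lemma \ref{lem:decomp}(ii), the expected length of the flow is at most
\begin{equation}\label{eq:alg}
w(R_0)+(1+O(1/\kappa))\mathrm{LP}+2^{\kappa^{27}}\kappa^{O(d)}L\,\omega(R)/q.
\end{equation}
By the choice of $q$, the last term is at most $\lambda\OPT(R)$.

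\smallskip\noindent{\bf The tour.}
In both cases we now have a connected flow with boundary zero that visits every hub. Add the recursive tours, each of which passes through the hub of its cluster. Replace the moved copy $(u',v')$ of each middle or outer request $(u,v)$ by the path $u',u,v,v'$. For each dropped request, add the cycle $\bar u,u,v,\bar u$. Each of these changes costs $O(Y_{uv})$, and the result is a tour of $R$.

\smallskip\noindent{\bf Cost.}
Fix an optimal tour $T$ with all vertices at terminals. Let $T_{\rm in}$ be the length of its inner arcs and $T_{\rm out}$ the length of the others. Let $Y$ be the sum of the charges of its arcs. By Lemma \ref{lem:decomp}(iii),
\begin{equation}\label{eq:charge}
\EE Y\le O(1/\kappa)\,\EE T_{\rm out}+\lambda\OPT(R).
\end{equation}
In each cluster, join to the hub both ends of every maximal run of $T$ in that cluster. This gives a tour of its inner requests. So the optima of the recursive instances sum to at most $T_{\rm in}+O(Y)$.

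Next contract each cluster to its hub, and route each outer arc through the ports of its two ends. This turns $T$ into a closed walk of length at most $T_{\rm out}+O(Y)$ that visits all hubs. If the top site is light, this walk is a tour of the single contracted instance.

Otherwise, take the part of the walk in a piece $P$, and add a closed walk through $N_P$. This is a cover $F_P$ of $R_P$, whose boundary $b_P$ lies on $N_P$. The arcs between pieces consist of $R_0$ and a flow with boundary $-\partial R_0-\sum_Pb_P$. If $b_P\in\mathcal B_P$, set $x_P(b_P)=1$. If not, set $x_P(0)=1$. This raises the transport term by at most $\|b_P\|$, and by Lemma \ref{lem:basic}(ii),
\[ g_P(0)+\|b_P\|\le2\omega(R_P)+\|b_P\|\le(1+2/\kappa)\|b_P\|\le(1+2/\kappa)w(F_P). \]
This choice of $x$ depends only on the decomposition. So by \eqref{eq:menu} and Lemma \ref{lem:decomp}(ii), given the decomposition we have
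\begin{equation}\label{eq:lp}
w(R_0)+\EE\,\mathrm{LP}\le(1+O(1/\kappa))(T_{\rm out}+O(Y))+\lambda\OPT(R).
\end{equation}

Suppose that the recursive calls have expected ratio at most $\rho\le2$. Combine \eqref{eq:charge} with \eqref{eq:alg} and \eqref{eq:lp}, or with Theorem \ref{thm:sparse} if the top site is light. The expected length of our tour is then at most
\[ \rho\,\EE T_{\rm in}+(1+C/\kappa)\,\EE T_{\rm out}+C\lambda\OPT(R), \]
where $C$ depends only on $d$. Since $T_{\rm in}+T_{\rm out}=\OPT(R)$, the ratio of the call is at most $\max\{\rho,1+C/\kappa\}+C\lambda$. By Lemma \ref{lem:decomp}(iv), the recursion has depth $O(L)$. By induction the final ratio is $1+C/\kappa+O(L\lambda)$. This is $1+O(1/\kappa)$, because $L\lambda\le\kappa^{O(d)}(2/e)^\kappa$.

\smallskip\noindent{\bf Runtime.}
Calls at the same depth have disjoint multisets of requests, so there are $O(nL)$ calls. The decomposition takes polynomial time. Each $\mathcal B_P$ has at most $O(\kappa^2q)^{|N_P|}=2^{\kappa^{O(d)}}$ integral members, and each needs one application of Theorem \ref{thm:sparse}.

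Nonzero lengths in the linear program are at least 1. Rounding them up to multiples of $1/\kappa$ therefore loses only a factor $1+1/\kappa$, and gives a rational program of size $2^{\kappa^{O(d)}}n^{O(1)}$. The total time is $2^{\kappa^{O(d)}}n^{O(1)}$, as required.
\end{proof}

\paragraph{Open problems.}
The proof of Theorem \ref{thm:convex} uses the linear structure of $\RR^d$, both in straightening the flow and in the random projection. Does the stacker crane problem have a PTAS in doubling metrics? It would also be interesting to replace the linear program by a near-linear time procedure, and to lower the power of $1/\eps$ in the exponent, which we have not tried to optimize.

\end{document}
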